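\documentclass{amsart}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{Mthm}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Principal bundles and actions of the plane Cremona group}
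\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to Cremona transformations, the principal bundles on the complex projective plane whose curve of jumping lines is reduced. The classes correspond to Nielsen classes of tuples of long root elements. As a consequence, every simple algebraic group gives an infinite series of primitive, generically infinitely transitive actions of the plane Cremona group. Gizatullin's actions on nets of quadrics belong to the symplectic series. The group $\Spin_8$ gives uncountably many non-conjugate primitive actions in dimension $19$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
We work over $\C$. Let $G$ be a simple, simply connected algebraic group with Lie algebra $\g$ and dual Coxeter number $h$. Two principal $G$-bundles $E,E'$ on $\PP^2$ are \emph{Cremona equivalent} if there are a smooth projective surface $S$ and birational morphisms $\pi,\pi'\colon S\to\PP^2$ such that $\pi^*E\simeq\pi'^*E'$. We then write $E'=f_*E$, where $f=\pi'\pi^{-1}\in\Bir(\PP^2)$. The \emph{charge} of $E$ is the integer $n$ defined by $c_2(\ad E)=2hn$. It is a Cremona invariant, and for $G=\SL_r$ it is the usual second Chern class.

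Suppose that $E$ is trivial on a general line. The lines on which it is not trivial form a divisor of degree $n$ in the dual plane (Section~\ref{sec:standard}). We say that $E$ is \emph{simply jumping} if this divisor is reduced. This is an open condition, analogous to simple branching for a cover of $\PP^1$. Hurwitz classified simply branched covers topologically by tuples of transpositions. We prove a counterpart for bundles, in which long root elements take the place of transpositions.

Let $\OO\subset\g$ be the adjoint orbit of a highest root vector. Fix affine coordinates $(x,y)$ on $\PP^2$. Given distinct $q_1,\dots,q_n\in\C$, arbitrary $p_1,\dots,p_n\in\C$ and $J=(J_1,\dots,J_n)\in\OO^n$, let $E(q,p,J)$ be the bundle obtained by regluing the trivial bundle along the lines $x=q_i$ by means of
\begin{equation}\label{eq:g}
g_i=\exp\frac{J_i}{(x-q_i)(y-p_i)}.
\end{equation}
Two elements of $\OO^n$ are \emph{Nielsen equivalent} if they are connected by the following moves:
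\begin{itemize}
\item[(N1)] replace $J_j$ by $\exp(s\ad J_i)J_j$, where $i\neq j$ and $s\in\C$;
\item[(N2)] multiply one entry by an element of $\C^*$;
\item[(N3)] conjugate all entries by the same element of $G$;
\item[(N4)] permute the entries.
\end{itemize}

\begin{Mthm}
Every simply jumping $G$-bundle of charge $n$ on $\PP^2$ is projectively equivalent to some $E(q,p,J)$. The bundles $E(q,p,J)$ and $E(q',p',J')$ are Cremona equivalent if and only if $J$ and $J'$ are Nielsen equivalent. This gives a bijection
\[
\left\{\begin{array}{c}\text{Cremona classes of simply jumping}\\ \text{$G$-bundles of charge $n$}\end{array}\right\}
\longleftrightarrow
\{\text{Nielsen classes in }\OO^n\}.
\]
\end{Mthm}

The right hand side can often be computed. For vector bundles the result is as follows.

\begin{cor}\label{cor:vb}
Let $E,E'$ be slope-stable, simply jumping vector bundles on $\PP^2$ with $c_1=0$, with the same rank and the same $c_2$. They are Cremona equivalent if and only if both or neither are self-dual.
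\end{cor}

\subsection{Previous results}
The rational actions of $\Bir(\PP^2)$ on varieties of higher dimension are poorly understood. The obvious ones come from points of $\PP^2$ and from tensors at these points. Gizatullin \cite{G99} found examples of another kind. Let $\mathbb S_2(n)$ be the birational quotient of the space of triples of symmetric $n\times n$ matrices by congruence. Let $\PGL_3(\C)$ act by linear substitutions, and let the standard quadratic involution $\sigma$ invert the three matrices. This defines a rational action of $\Bir(\PP^2)$. Urech and Zimmermann \cite{UZ19} deduce this from their presentation of the Cremona group, and they propose to study the geometry of these actions.

Recall that a rational action on $X$ is \emph{primitive} if there is no equivariant dominant rational map $X\dashrightarrow Y$ with $0<\dim Y<\dim X$. Urech \cite{U18} proved that Gizatullin's action is primitive for $n=2$. He also classified the algebraic actions of $\Bir(\PP^2)$ on threefolds.

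That the Cremona group acts birationally on moduli spaces of vector bundles with $c_1=0$ is due to Artamkin \cite{A91}, who also studied the action of polynomial automorphisms on pairs of matrices \cite{A89}. The link between bundles, jumping lines and nets of quadrics is due to Barth \cite{B77}.

Our proof builds on three known ideas. The first is to describe a framed bundle by local data along the jumping lines of a pencil \cite{BHMM93,BFG06}. The second is that, for matrices, a linear shear acts through the spin Calogero--Moser system of Gibbons and Hermsen \cite{GH84}; we show that this remains true for every $G$. The third is to prove transitivity by means of such flows, as in \cite{BW00,BP11}. The moves (N1) and (N2) appear, for triples, in work of Cohen, Steinbach, Ushirobira and Wales, from which we need the following.

\begin{thm}[\cite{CSUW01}]\label{thm:csuw}
The least number $t(G)$ of elements of $\OO$ that generate $\g$ is $r+1$ in types $A_r$ and $B_r$ $(r\geq3$ for $B_r)$, $2r$ in type $C_r$, $r$ in type $D_r$ $(r\geq4)$, $4$ in type $G_2$, and $5$ in types $F_4,E_6,E_7,E_8$.
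\end{thm}

\subsection{New actions of the Cremona group}
The bundles in a given Cremona class are birationally parametrised by a unirational variety on which $\Bir(\PP^2)$ acts rationally (Section~\ref{sec:actions}). When $\OO^n$ contains a dense Nielsen class, we denote the corresponding variety by $X(G,n)$. We call an action on $X$ \emph{generically infinitely transitive} if, for every $m$, some orbit in $X^m$ contains a dense open set.

\begin{thm}\label{thm:actions}
Suppose that $n>t(G)$, or that $n=t(G)$ and $G$ is of type $A$ or $C$. Then $\OO^n$ contains a dense Nielsen class, and $X(G,n)$ has dimension $2hn-\dim G$. The action of $\Bir(\PP^2)$ on $X(G,n)$ is primitive and generically infinitely transitive. Actions attached to different pairs $(G,n)$ with $n>t(G)$ are not conjugate.
\end{thm}

For instance, $E_8$ gives a primitive action in dimension $60n-248$ for each $n\geq6$. The varieties $X(\SL_2,n)$ are rational \cite{K92}, so we obtain primitive homomorphisms $\Bir(\PP^2)\to\Bir(\PP^{4n-3})$ for all $n\geq2$.

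The hypothesis on $n$ cannot simply be replaced by $n\geq t(G)$, because triality produces a continuous invariant.

\begin{thm}\label{thm:spin}
For $G=\Spin_8$ and $n=4$, the general Nielsen classes have codimension one. They give uncountably many pairwise non-conjugate, primitive, generically infinitely transitive actions of $\Bir(\PP^2)$ on varieties of dimension $19$.
\end{thm}

We now return to Gizatullin's construction. A \emph{net} is a triple $(A_1,A_2,A_3)$ of $n\times n$ matrices, taken up to $A_i\mapsto PA_iP'$ with $P,P'\in\GL_n$, whose \emph{discriminant} $\det(\sum z_iA_i)$ is not zero. It is \emph{symmetric} if it is represented by symmetric matrices. A \emph{Gizatullin move} is a linear substitution, or the inversion of the three matrices when they are all invertible. Put
\[
r(A)=\operatorname{rank}\begin{pmatrix}0&A_3&-A_2\\-A_3&0&A_1\\A_2&-A_1&0\end{pmatrix}-2n.
\]
For $A=(X,Y,1)$ this is the rank of $[X,Y]$.

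\begin{thm}\label{thm:giz}
Let $n\geq2$.
\begin{enumerate}
\item Two nets with reduced irreducible discriminants are connected by Gizatullin moves if and only if they have the same invariant $r$ and both or neither are symmetric.
\item Gizatullin's action on $\mathbb S_2(n)$ is conjugate to the action on $X(\Sp_{2\lfloor n/2\rfloor},n)$. In particular it is primitive and generically infinitely transitive.
\end{enumerate}
\end{thm}

We do not classify all primitive actions of $\Bir(\PP^2)$. We also leave open the question in \cite{UZ19} of whether the action of $\PGL_3(\C)$ on $\mathbb S_2(n)$ is conjugate to its action on plane curves of degree $n$.

\section{Coordinates on the space of bundles}

\subsection{Preliminaries}\label{sec:prelim}
Normalise the invariant form on $\g$ so that $(e,f)=1$ for an $\mathfrak{sl}_2$-triple $(e,[e,f],f)$ with $e\in\OO$. The following facts are standard. The orbit $\OO$ is stable under $\C^*$, spans $\g$ and has dimension $2h-2$. As a module over the above $\mathfrak{sl}_2$, the algebra $\g$ is the sum of $\mathfrak{sl}_2$, of $2h-4$ copies of $\C^2$ and of a trivial module. Finally,
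\begin{equation}\label{eq:extremal}
[J,[J,b]]=-2(J,b)J\qquad\text{for }J\in\OO,\ b\in\g.
\end{equation}

If a group of automorphisms of a variety is generated by connected algebraic groups, then its orbits are irreducible and locally closed \cite[Proposition 1.3]{AFKKZ13}. This applies to the group generated by (N1)--(N3). Hence a Nielsen class is constructible, $S_n$ permutes its components transitively, and two classes with the same closure are equal.

Since $G$ is affine, an isomorphism of $G$-bundles defined outside a finite subset of a smooth surface extends to the whole surface. The same holds over $\C[\varepsilon]$, where $\varepsilon^2=0$. Bundles on a smooth surface correspond to bundles on its blow-up at a point that are trivial on the exceptional curve, and this correspondence works in families.

Let $\cB$ be the stack of $G$-bundles of charge $n$ on $\PP^2$. Triviality on a rational curve is an open condition. So for each $f\in\Bir(\PP^2)$, the operation $f_*$ is an isomorphism $\cB_f\to\cB_{f^{-1}}$ between open substacks of $\cB$.

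Let $\ell_\infty$ be the line at infinity. The $G$-bundles of charge $n$ with a trivialisation along $\ell_\infty$ have a fine moduli scheme $\cM$, which is smooth of dimension $2hn$ \cite[Section 3]{BFG06}. By the correspondence above, $\cM$ does not change if we compactify $\C^2$ by $Q=\PP^1\times\PP^1$ or by another Hirzebruch surface. In particular, the following groups act algebraically on $\cM$: the group $G$, by change of trivialisation; the group of shears $(x+sy,y)$; and the group of maps $(x,y+\varphi(x))$ with $\varphi\in\C[x]$ of bounded degree.

\subsection{Standard bundles}\label{sec:standard}
Consider a family $E$ of $G$-bundles on $\PP^1$. The bundle $\ad E(-1)$ has Euler characteristic zero on the fibres. Its determinant of cohomology gives, locally on the base, a function $\vartheta$ that vanishes exactly where the fibre is a non-trivial bundle. For a bundle on $Q$ that is trivial on a general fibre of the first projection, Riemann--Roch shows that the divisor of $\vartheta$ has degree $c_2(\ad E)$. The same is true for the family of lines in $\PP^2$.

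We first construct a model. Let $(u,v)$ be coordinates on $Q$. Glue an $\SL_2$-bundle from frames $t$ on $\{u\neq0\}$, $t'$ on $\{u\neq\infty,v\neq0\}$ and $t''$ on $\{u\neq\infty,v\neq\infty\}$, by
\[
t'=t\begin{pmatrix}1&\frac1{uv}\\0&1\end{pmatrix},\qquad
t''=t\begin{pmatrix}\frac1u&0\\v&u\end{pmatrix}=t'\begin{pmatrix}0&-\frac1v\\v&u\end{pmatrix}.
\]
Its only non-trivial fibre over the $u$-line is $u=0$, of type $\cO(1)\oplus\cO(-1)$. The section $t_1=t_1'=ut''_1-vt''_2$ has a single simple zero, so $c_2=1$. The determinant of cohomology of this bundle twisted by $\cO(0,-1)$ therefore has a simple zero at $u=0$. In particular, the Kodaira--Spencer class at $u=0$ is not zero.

Let $\cF$ be the $G$-bundle induced from it by the highest root $\alpha$. Then $c_2(\ad\cF)=2h$, so $\vartheta$ vanishes to order $2h$ at $u=0$. Moreover, $\cF$ is a miniversal deformation of its fibre at $u=0$, whose deformation space has dimension one.

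\begin{lem}\label{lem:local}
In every family, $\vartheta$ is locally a unit times the $2h$-th power of a function. A family over $\C[[u]]$ for which $\vartheta$ has order exactly $2h$ is isomorphic to the one given by $\cF$.
\end{lem}

\begin{proof}
By Grothendieck's theorem, the $G$-bundles on $\PP^1$ are the bundles $E_\lambda$, where $\lambda$ is a dominant cocharacter. If $\g=\bigoplus\g_j$ is the grading by $\lambda$, then $\ad E_\lambda=\bigoplus\g_j\otimes\cO(j)$. We first observe:
\begin{equation}\label{eq:star}
\text{if $\dim\g_2=1$ and $\g_j=0$ for $j>2$, then $\lambda=\alpha^\vee$.}
\end{equation}
Indeed, $\g_2$ is then the root space of $\alpha$. If $\beta$ is a root with $\langle\beta,\alpha^\vee\rangle=1$, then $\beta$ and $\alpha-\beta$ have degree at most one, and their degrees add up to two. So both have degree one. These roots, together with $\alpha$, span the weight space, which proves \eqref{eq:star}.

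Let $T$ be the smooth base of a miniversal deformation of $E_\lambda$. The locus of fibres isomorphic to $E_\mu$ has codimension $h^1(\ad E_\mu)$. By \eqref{eq:star}, this equals one only for $\mu=\alpha^\vee$. So at a general zero of $\vartheta$ the family is a smooth pull-back of $\cF$. Hence $\vartheta=\theta^{2h}$ up to a unit, where $\theta$ is a reduced equation of the non-trivial locus. This proves the first assertion.

Suppose that $\theta$ has order one along some arc through the origin of $T$. Then $d\theta$ spans a line in
\[
H^1(\ad E_\lambda)^*=H^0(\ad E_\lambda(-2))=\bigoplus_{j\geq2}\g_j\otimes\operatorname{Sym}^{j-2}\C^2.
\]
This line is stable under the automorphisms of $E_\lambda$, and under the action of $\SL_2$ on $\PP^1$, which lifts to $E_\lambda$. The latter forces it to lie in $\g_2$. The former shows that it is stable under $\g_0$ and killed by $\g_j$ for $j>0$. It is therefore the highest root space. Consequently $\g_j=0$ for $j>2$, and $\g_2$, which is generated by the highest root space as a $\g_0$-module, is a line. By \eqref{eq:star}, $\lambda=\alpha^\vee$.

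The given family is thus miniversal, so it is obtained from $\cF$ by a substitution $u\mapsto a^2u$ with $a\in\C[[u]]^*$. This substitution multiplies the transition matrix from $t'$ to $t''$ on both sides by $\operatorname{diag}(a^{-1},a)$, so it does not change the isomorphism class.
\end{proof}

For a bundle of charge $n$ on $\PP^2$, the divisor of jumping lines is $\frac1{2h}\operatorname{div}\vartheta$. It has degree $n$.

The next lemma removes holomorphic factors from the left of \eqref{eq:g}. Let $R$ be $\C$ or $\C[\varepsilon]$, and put $R(v)=R\otimes\C(v)$.

\begin{lem}\label{lem:absorb}
Let $J\in\OO$ and $\gamma\in G(R[[u]])$, with $\gamma\equiv(1+ub)\gamma_0$ modulo $u^2$. Put $J'=\Ad(\gamma_0)J$ and $c=(b,J')$. Then
\[
\gamma\exp\frac J{uv}\ \in\ \exp\frac{J'}{u(v+c)}\cdot G(R(v)[[u]]).
\]
\end{lem}

\begin{proof}
Complete $J'$ to an $\mathfrak{sl}_2$-triple $(J',[J',f],f)$. We can write $\gamma=\exp(cuf)\exp(u\beta)\gamma_0$, with $\beta\in\g\otimes R[[u]]$ and $(\beta(0),J')=0$. Moving $\gamma_0$ to the right of $\exp(J/uv)$ replaces $J$ by $J'$. By \eqref{eq:extremal},
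\[
\Ad\Big(\exp\frac{-J'}{uv}\Big)(u\beta)=u\beta-\frac{[J',\beta]}v-\frac{(J',\beta)}{uv^2}J',
\]
which has no pole at $u=0$. So $\exp(u\beta)$ can also be moved to the right. The remaining factor is handled by the following identity in $\SL_2$:
\[
\begin{pmatrix}1&0\\cu&1\end{pmatrix}\begin{pmatrix}1&\frac1{uv}\\0&1\end{pmatrix}
=\begin{pmatrix}1&\frac1{u(v+c)}\\0&1\end{pmatrix}\begin{pmatrix}\frac v{v+c}&0\\cu&\frac{v+c}v\end{pmatrix}.\qedhere
\]
\end{proof}

Let $Z$ be the variety of all triples $(q,p,J)$ with distinct $q_i$. We now define $E(q,p,J)$ precisely. Take the trivial bundle, with frame $t$, on the complement in $Q$ of the fibres $x=q_i$. Extend it across the $i$-th fibre by the model above, with $u=x-q_i$, $v=y-p_i$ and a homomorphism $\SL_2\to G$ whose differential sends $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ to $J_i$. The frame $t$ induces a trivialisation along both curves $x=\infty$ and $y=\infty$. So the bundle can be transferred to $\PP^2$, and $t$ trivialises it along $\ell_\infty$. The bundle is characterised by the following property:
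\begin{equation}\label{eq:char}
\begin{array}{l}
\text{there is a rational section $t$ that is regular outside the lines $x=q_i$,}\\
\text{such that $tg_i$ is regular at the generic point of the $i$-th line.}
\end{array}
\end{equation}
It has charge $n$. The pencil $x=\mathrm{const}$ contains exactly $n$ jumping lines, so the bundle is simply jumping.

\begin{prop}\label{prop:standard}
\leavevmode
\begin{enumerate}
\item After a general linear change of coordinates, a simply jumping bundle of charge $n$ is isomorphic to some $E(q,p,J)$.
\item Two points of $Z$ give isomorphic bundles if and only if they are in the same orbit of $G\times S_n$.
\item The map $Z/S_n\to\cM$ is an open immersion. Hence $[Z/(G\times S_n)]$ is an open substack of $\cB$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) In general coordinates, $\ell_\infty$ is not a jumping line, and the pencil $x=\mathrm{const}$ meets the divisor of jumping lines transversally, at $q_1,\dots,q_n$. Transfer the bundle to $Q$ and trivialise it along $y=\infty$. This trivialisation extends uniquely to a frame $t$ on the complement of the jumping fibres.

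By Lemma~\ref{lem:local}, the bundle is isomorphic to $\cF$ over $\C[[u]]$, where $u=x-q_i$. The frame called $t$ in the model becomes $t\gamma$, with $\gamma\in G(\C((u)))$. Both frames extend across $u=0$ after restriction to $y=\infty$, so $\gamma\in G(\C[[u]])$. Now Lemma~\ref{lem:absorb} gives \eqref{eq:char} for suitable $p_i$ and $J_i$.

(2) Suppose that $E(q,p,J)\simeq E(q',p',J')$. The jumping lines agree, so we may assume that $q=q'$. The two rational sections differ by a morphism from $(\PP^1\setminus\{q_i\})\times\PP^1$ to $G$, which can only depend on $x$. Restriction to $y=\infty$ shows that it is constant, and after a conjugation we may assume it is $1$. Then $g_i^{-1}g_i'$ is regular along $x=q_i$. It is also a polynomial in $(x-q_i)^{-1}$ with constant term $1$. So $g_i=g_i'$, which gives $p_i=p_i'$ and $J_i=J_i'$. The converse is clear.

(3) The construction works in families, because locally on $\OO$ an element can be conjugated to a fixed one. The proof of (2) shows that $Z/S_n\to\cM$ is injective. Both sides are smooth of dimension $2hn$, so Zariski's main theorem applies.
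\end{proof}

\subsection{Two kinds of transformations}

\begin{lem}\label{lem:jonq}
Let $f(x,y)=(\mu(x),a(x)y+b(x))$, where $\mu\in\PGL_2(\C)$ and $a,b\in\C(x)$. Suppose that $\mu$, $a$, $a^{-1}$ and $b$ are regular at all the $q_i$. Then $f_*E(q,p,J)=E(q',p',J')$, where
\[
q_i'=\mu(q_i),\qquad p_i'=a(q_i)p_i+b(q_i),\qquad J_i'=\mu'(q_i)a(q_i)J_i.
\]
\end{lem}

\begin{proof}
The map $f$ is a local isomorphism of $Q$ along the jumping fibres. Away from these fibres the bundle is trivial, also on a resolution of $f$. In the coordinates $(x',y')=f(x,y)$, the function
\[
\frac1{(x-q_i)(y-p_i)}-\frac{\mu'(q_i)a(q_i)}{(x'-q_i')(y'-p_i')}
\]
is regular at the generic point of $x=q_i$. The claim follows from \eqref{eq:char}.
\end{proof}

Write $q_{ij}=q_i-q_j$. Let $N_{ij}$ be the vector field that generates the move (N1): it moves $J_j$ with velocity $[J_i,J_j]$ and fixes all other coordinates.

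\begin{lem}\label{lem:shear}
The vector field on $\cM$ generated by the shears $(x+sy,y)$ pulls back to the following vector field on $Z$:
\[
\Xi=\sum_ip_i\partial_{q_i}-2\sum_{i\neq j}\frac{(J_i,J_j)}{q_{ij}^3}\,\partial_{p_i}+\Xi',
\qquad\text{where}\quad\Xi'=-\sum_{i\neq j}\frac{N_{ji}}{q_{ij}^2}.
\]
\end{lem}

\begin{proof}
Transport the bundle and its section $t$ by $(x+\varepsilon y,y)$. With $u=x-q_i$ and $v=y-p_i$, the function $1/uv$ in \eqref{eq:g} becomes
\[
\frac1{(u-\varepsilon y)v}=\frac{\varepsilon}{u^2}+\frac1{(u-\varepsilon p_i)v}.
\]
Replace $t$ by $\tilde t=t\big(1+\varepsilon\sum_jJ_j(x-q_j)^{-2}\big)$, which gives the same trivialisation along $\ell_\infty$. Put $b_i(x)=\sum_{j\neq i}J_j(x-q_j)^{-2}$. Then
\[
\tilde t\,\big(1-\varepsilon b_i(x)\big)\exp\frac{J_i}{(u-\varepsilon p_i)v}
\]
is regular at the generic point of the $i$-th line. By Lemma~\ref{lem:absorb}, the section $\tilde t$ satisfies \eqref{eq:char} with the parameters
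\[
q_i+\varepsilon p_i,\qquad p_i+\varepsilon\,(b_i'(q_i),J_i),\qquad J_i-\varepsilon\,[b_i(q_i),J_i].\qedhere
\]
\end{proof}

We record two consequences of this formula:
\begin{equation}\label{eq:brackets}
[\partial_{p_i},\Xi]=\partial_{q_i},\qquad
[\partial_{q_i},[\partial_{q_j},\Xi']]=6q_{ij}^{-4}(N_{ij}+N_{ji})\quad(i\neq j).
\end{equation}

\section{Proof of the Main Theorem}

We first realise the Nielsen moves by Cremona transformations. For later use we treat several bundles at once. Let $Z_m\subset Z^m$ be the open set where all $mn$ coordinates $q_i$ are distinct.

\begin{prop}\label{prop:trans}
Let $(z_1,\dots,z_m)$ and $(z_1',\dots,z_m')$ be points of $Z_m$. Suppose that, for every $k$, the $\OO^n$-components of $z_k$ and $z_k'$ are Nielsen equivalent. Then there is $f\in\Bir(\PP^2)$ such that $f_*E(z_k)=E(z_k')$ for all $k$.
\end{prop}

\begin{proof}
Call two points of $Z_m$ \emph{related} if such an $f$ exists. We index the coordinates by $1\leq i\leq mn$, in $m$ blocks. The moves (N3) and (N4) give related points. So does (N2), by Lemma~\ref{lem:jonq} and interpolation. It remains to change $(q,p)$ and to realise (N1).

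Let $\Gamma$ be the group of automorphisms of $\cM^m$ generated by the diagonal actions of the maps $(x+sy,y)$ and $(x,y+\varphi(x))$, with $\deg\varphi<mn$. Let $\mathfrak D$ be the set of regular vector fields on $Z_m$ that preserve the pull-back of the ideal of every closed $\Gamma$-stable subset of $\cM^m$. It is a Lie algebra and a module over the regular functions. Two points on an integral curve of an element of $\mathfrak D$ have images in $\cM^m$ with the same $\Gamma$-orbit closure. Since orbits are locally closed, these images are in the same orbit, and the two points are related.

The algebra $\mathfrak D$ contains the fields $\sum\varphi(q_i)\partial_{p_i}$. Inverting a Vandermonde matrix, we find that it contains every $\partial_{p_i}$. It also contains the sum of the fields $\Xi$ of the $m$ blocks. By \eqref{eq:brackets}, it contains every $\partial_{q_i}$, then the sum of the fields $\Xi'$, and then $N_{ij}+N_{ji}$ for $i\neq j$ in the same block.

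The space of coordinates $(q,p)$ is connected, so we may change these coordinates arbitrarily. The flow of $N_{ij}+N_{ji}$ conjugates the pair $(J_i,J_j)$ by $\exp s(J_i+J_j)$ and fixes the other entries. Combining it with (N2), we can conjugate this pair by $\exp(aJ_i+bJ_j)$ for all $a,b\in\C^*$.

After a conjugation by $\gamma_1$, the operation with the parameters of $\gamma_2$ is the conjugation by $\gamma_1\gamma_2\gamma_1^{-1}$. So we can conjugate the pair by any element of the group generated by the $\exp(aJ_i+bJ_j)$. A group generated by one-parameter subgroups is a connected Lie subgroup, and here its Lie algebra contains $J_i$. It therefore contains $\exp(sJ_i)$, and conjugating the pair by this element is the move (N1).
\end{proof}

For a Nielsen class $\cN$, let $Z_\cN\subset Z$ be the set of triples with $J\in\cN$, and let $W_\cN$ be the closure of its image in $\cB$. The set $W_\cN$ is irreducible. By Proposition~\ref{prop:standard}, its preimage in $Z$ is the closure of $Z_\cN$.

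\begin{prop}\label{prop:inv}
For every $f\in\Bir(\PP^2)$, the set $W_\cN\cap\cB_f$ is non-empty, and $f_*$ maps it onto $W_\cN\cap\cB_{f^{-1}}$.
\end{prop}

\begin{proof}
The assertion says that $f_*$ is defined at the generic point of $W_\cN$ and fixes it. The maps $f$ with this property form a group. It contains all maps $(\mu(x),a(x)y+b(x))$, by Lemma~\ref{lem:jonq}.

The field $\Xi$ is a combination of the $\partial_{q_i}$, $\partial_{p_i}$ and $N_{ij}$, so it is tangent to the closure of $Z_\cN$. By Lemma~\ref{lem:shear}, the closure of the image of $Z_\cN$ in $\cM$ is stable under the shears $(x+sy,y)$. So the group contains these shears as well.

It thus contains the affine group and the maps $(1/x,y/x)$ and $(1/x,y)$. Hence it contains $\PGL_3(\C)$ and $\sigma$, and it equals $\Bir(\PP^2)$ by the Noether--Castelnuovo theorem.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
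The first assertion is Proposition~\ref{prop:standard}(1). Nielsen equivalence implies Cremona equivalence by Proposition~\ref{prop:trans}.

Conversely, suppose that $f_*E(q,p,J)=E(q',p',J')$, and let $\cN,\cN'$ be the classes of $J,J'$. By Proposition~\ref{prop:inv}, the second bundle lies in $W_\cN$. So $J'\in\overline\cN$, and hence $\cN'\subset\overline\cN$. By symmetry the two classes have the same closure, so they are equal.
\end{proof}

\section{Nielsen classes}

\begin{lem}\label{lem:redundant}
If some $n-1$ entries of $J\in\OO^n$ generate $\g$, then the class of $J$ is dense. In particular, there is a dense class if $n>t(G)$, and it contains all generating tuples if $n>\dim G$.
\end{lem}

\begin{proof}
Let $\cN$ be the class. Let $U\subset\OO^{n-1}$ be the set of generating tuples $I$ with $\{I\}\times\OO\subset\cN$. When the first $n-1$ entries generate $\g$, the moves (N1) let all of $G$ act on the last entry. So $U$ is not empty.

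Let $I\in U$ and $e\in\OO$. Placing $e$ in the last position, we can replace any entry $I_j$ by $\exp(s\ad e)I_j$. The result is in $U$ for all but finitely many $s$. Hence $\overline U$ is stable under $G^{n-1}$, so $U$ is dense, and so is $\cN$. For the last assertion, note that a minimal generating set has at most $\dim\g$ elements.
\end{proof}

In $\mathfrak{sl}(V)$, the elements of $\OO$ are the non-zero tensors $v\otimes w\in V\otimes V^*$ with $w(v)=0$. In $\mathfrak{sp}(V,\omega)$, they are those with $w=\omega(v,\cdot)$. For a tuple $J_i=v_i\otimes w_i$ with $n\geq2$, put $c_{ij}=w_i(v_j)$ and
\[
\delta_{ijk}=c_{ij}c_{jk}c_{ki}+c_{ji}c_{ik}c_{kj}=\tr(J_iJ_jJ_k+J_kJ_jJ_i).
\]
Call the tuple \emph{connected} if the $v_i$ span $V$, the $w_i$ span $V^*$, and the directed graph of the pairs $(i,j)$ with $c_{ij}\neq0$ is strongly connected. A tuple that acts irreducibly on $V$ is connected. Indeed, a proper set of vertices with no incoming edge would give a proper invariant subspace, spanned by the corresponding $v_j$.

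\begin{lem}\label{lem:AC}
Let $J$ be a connected tuple, and let $\cN$ be its orbit under the moves \textup{(N1)} and \textup{(N2)}. Exactly one of the following holds.
\begin{itemize}
\item[(a)] The $J_i$ lie in $\mathfrak{sp}(V,\omega)$ for some symplectic form $\omega$, and $\cN$ is dense in $\OO(\mathfrak{sp}(V,\omega))^n$.
\item[(b)] Some $\delta_{ijk}$ does not vanish identically on $\cN$, and $\cN$ is dense in $\OO(\mathfrak{sl}(V))^n$.
\end{itemize}
\end{lem}

\begin{proof}
The cases exclude each other, because the $\delta_{ijk}$ vanish on a symplectic Lie algebra. The moves preserve the Lie algebra generated by the tuple and the two spans. Since $\cN$ is irreducible, we may replace $J$ by a general element of $\cN$.

Moving $J_l$ by $J_k$ gives
\begin{equation}\label{eq:move}
v_l\mapsto v_l+sc_{kl}v_k,\qquad w_l\mapsto w_l-sc_{lk}w_k.
\end{equation}
This replaces $c_{il}$ by $c_{il}+sc_{ik}c_{kl}$. Strong connectedness therefore implies that $c_{ij}\neq0$ for all $i\neq j$.

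Suppose that all $\delta_{ijk}$ vanish. Rescale the pairs $(v_j,w_j)$, without changing $J_j$, so that $c_{j1}=-c_{1j}$. The equations $\delta_{1jk}=0$ then say that $(c_{ij})$ is skew-symmetric. So $\omega(v_i,v_j)=c_{ij}$ defines a symplectic form with $w_i=\omega(v_i,\cdot)$. By \eqref{eq:move} and (N2), we can move $v_j$ in the direction of every $v_i$ while fixing the other vectors. These directions span $V$, so (a) holds.

Suppose now that $\delta_{ijk}\neq0$, and let $l$ be a fourth index. Under \eqref{eq:move}, $\delta_{ijl}$ becomes a polynomial in $s$ with leading term $-s^2c_{kl}c_{lk}\delta_{ijk}$. Hence $\delta_{ijl}\neq0$ at a general point of $\cN$. Repeating this, we find that $\delta$ is non-zero for every triple of distinct indices.

Fix $j$, and consider the tangent vectors to $\cN$ that move only $(v_j,w_j)$. For distinct $i,k\neq j$, let $P$ be the projection of $V$ onto $\Pi=\langle v_i,v_k\rangle$ along $\ker w_i\cap\ker w_k$. The elements $J_i,J_k$ generate $\mathfrak{sl}(\Pi)$, and
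\[
w_j(Pv_j)=\delta_{ijk}/(c_{ik}c_{ki})\neq0.
\]
Put $a=c_{jk}v_i-c_{ji}v_k$. Then $w_j(a)=0$, so $a\otimes w_jP$ belongs to $\mathfrak{sl}(\Pi)$. It moves $(v_j,w_j)$ in the direction $(a,0)$. As $i$ and $k$ vary, these vectors $a$, together with $v_j$, span $\ker w_j$. Dually, we obtain all directions $(0,b)$ with $b(v_j)=0$. Finally, $N_{ij}$ gives a direction $(a,b)$ with $w_j(a)\neq0$. Together these span the tangent space of the quadric $w(v)=0$, so (b) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vb}]
We may assume that the rank is at least two and that the bundles are of the form $E(q,p,J)$ for $\SL(V)$. A subspace of $V$ stable under all $J_i$ defines a subsheaf with $c_1=0$, since the $g_i$ are unipotent. By stability, $J$ acts irreducibly, so Lemma~\ref{lem:AC} applies.

Self-duality is a Cremona invariant, and it holds in case (a). If $E(q,p,J)$ is self-dual, then $J$ is conjugate to $(-J_i^T)_i$ by Proposition~\ref{prop:standard}(2), so all $\delta_{ijk}$ vanish. By the Main Theorem they then vanish on the whole class, which excludes (b). Since two dense classes coincide, each of the two cases gives at most one Nielsen class. The Main Theorem completes the proof.
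\end{proof}

\section{Proofs of the theorems on actions}\label{sec:actions}

\subsection{Primitivity and conjugacy}
Let $\cN$ be an irreducible Nielsen class. Put $L=\C(Z_\cN)^G$ and $K=L^{S_n}$, and let $X(\cN)$ be a variety with function field $K$. It is unirational, since $\cN$ is dominated by a product of rational groups. By Rosenlicht's theorem and Proposition~\ref{prop:standard}, its general points are isomorphism classes of bundles.

By Proposition~\ref{prop:inv}, the group $\Bir(\PP^2)$ acts rationally on $X(\cN)$, and $\PGL_3(\C)$ acts algebraically. By Proposition~\ref{prop:trans}, the action is generically infinitely transitive.

A \emph{basic function} on $\OO^n$ is a function $(J_j,w)$, where $w$ is a Lie monomial in the $J_i$ with $i\neq j$. Let $F\subset L$ be the field generated by the $q_i$, the $p_i$ and the basic functions.

\begin{lem}\label{lem:recover}
\leavevmode
\begin{enumerate}
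\item If $L$ is algebraic over $F$, then the action on $X(\cN)$ is primitive.
\item Suppose that the actions on $X(\cN)$ and $X(\cN')$ are conjugate, where the groups $G,G'$ may differ. Then $n=n'$, and the conjugacy extends to an isomorphism $L\simeq L'$ that matches the $q_i$, the $p_i$ and all basic functions.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D_i$ be the vector field that rescales $J_i$. For $\varphi\in\C[x]$, differentiate the families $(x,y+s\varphi(x))$, $(x,(1+s\varphi(x))y)$ and $(x+sy,y)$ at $s=0$. This gives the following derivations of $K$:
\[
A_\varphi=\sum_i\varphi(q_i)\partial_{p_i},\qquad B_\varphi=\sum_i\varphi(q_i)(p_i\partial_{p_i}+D_i),\qquad\Xi.
\]
Once the $q_i$ are known, we can recover $F$ from these derivations, as follows. Linear algebra gives $\partial_{p_i}$. Then $p_i=\Xi q_i$ gives $p_i$, and hence $D_i$. The first formula of \eqref{eq:brackets} gives $\partial_{q_i}$, and
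\[
(J_i,J_j)=-\tfrac16\,q_{ij}^4\,\partial_{q_j}\Xi p_i.
\]
This determines $\Xi'$, hence $N_{ij}+N_{ji}$ by \eqref{eq:brackets}, and then $N_{ij}=[D_i,N_{ij}+N_{ji}]$. Applying the fields $N_{kj}$ repeatedly to $(J_i,J_j)$ produces functions that span the basic functions.

(1) Let $K'\neq\C$ be a subfield of $K$ that contains $\C$ and is stable under $\Bir(\PP^2)$. Let $M$ be its algebraic closure in $L$. The three derivations preserve $M$. Indeed, let $\eta$ be the product of the differentials of a transcendence basis of $K'$. For $z\in K'$ and each of our families $f_s$ we have $d(f_s^*z)\wedge\eta=0$, and we can differentiate this identity in $s$.

The translations in $y$ act non-trivially on $K'$. Otherwise the kernel of the action would contain the simple group $\PGL_3(\C)$. It would then contain $\sigma$, because of the relations $\sigma^2=(\sigma\tau)^3=1$ with $\tau=(1-x,1-y)$. This contradicts the existence of a dense orbit.

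So there is $z\in K'$ with $\partial_{p_i}z\neq0$ for some $i$, and by symmetry for all $i$. The sequence $A_{x^k}z=\sum_iq_i^k\partial_{p_i}z$ lies in $M$. Its minimal linear recurrence has characteristic polynomial $\prod(x-q_i)$, whose coefficients therefore lie in $M$. Hence $q_i\in M$, and the procedure above gives $F\subset M$. So $M=L$, which proves (1).

(2) A conjugacy matches the three derivations on the two sides. The polynomial $\prod(x-q_i)$ gives the minimal linear recurrence over $K$ of the sequence of derivations $A_{x^k}$, and $L$ is its splitting field. So $n=n'$, and the conjugacy extends to an isomorphism $L\simeq L'$ that matches the $q_i$. The procedure above shows that it matches the other functions too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:actions}]
The dense class exists by Lemmas~\ref{lem:redundant} and~\ref{lem:AC}. A generating tuple has finite stabiliser in $G$, which gives the dimension.

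Let $n>t(G)$. For a general $J$, the first $n-1$ entries define a surjection from the free Lie algebra $\mathfrak f$ on $n-1$ generators onto $\g$. The basic functions determine the linear form $w\mapsto(J_n,w)$ on $\mathfrak f$. Since $\g$ is simple, the kernel of $\mathfrak f\to\g$ is the largest ideal on which this form vanishes. So the basic functions determine $(\g;J_1,\dots,J_n)$ up to isomorphism. As $\g$ has finitely many outer automorphisms, $L$ is algebraic over $F$. Both primitivity and non-conjugacy now follow from Lemma~\ref{lem:recover}.

In types $A$ and $C$, the basic functions include $c_{ij}c_{ji}$ and $c_{ij}c_{jk}c_{ki}-c_{ji}c_{ik}c_{kj}$. These determine each product $c_{ij}c_{jk}c_{ki}$ up to two choices. They therefore determine a general matrix $(c_{ij})$ up to diagonal conjugation and finitely many choices. This matrix determines a connected tuple up to conjugation. So $L$ is algebraic over $F$ for $n=t(G)$ as well.
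\end{proof}

\subsection{The group $\Spin_8$}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
Write $\g=\Lambda^2V$ with $\dim V=8$. The orbit $\OO$ has dimension $10$ and consists of the decomposable bivectors whose planes are isotropic.

\emph{An invariant.} Put $\mathrm{Pf}(J)=J_1\wedge J_2\wedge J_3\wedge J_4$. This function is invariant under (N1), since $\exp(sJ_i)$ changes every vector by an element of the plane of $J_i$. Let $\mathrm{Pf}'$ be its transform under a triality automorphism. Both functions are $G$-invariant, symmetric and multilinear. On a Cartan subalgebra, the associated quartics are proportional to $x_1x_2x_3x_4$ and to a product of four half-spin weights. So the two functions are not proportional on $\g^4$, nor on $\OO^4$, since $\OO$ spans $\g$. Hence $\mathrm{Pf}'/\mathrm{Pf}$ is a non-constant Nielsen invariant. It follows that all classes have dimension at most $39$, and that every dense open subset of $\OO^4$ meets uncountably many classes.

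\emph{General triples.} Write $V=W\oplus W^*\oplus U$ with $\dim W=3$, and let $H=\SL(W)$. The normaliser of $H$ in $G$ has dimension $10$. The conjugates of the generating triples of long root elements of $\mathfrak{sl}(W)$ thus form a set of dimension $28+12-10=30$, which is dense in $\OO^3$. So for a general $J\in\OO^4$ we may assume that $J_1,J_2,J_3$ generate $\mathfrak{sl}(W)$. By Lemma~\ref{lem:AC}, the class of this triple is dense in $\OO^3$.

\emph{The fourth entry.} The plane of a general $J_4$ is the graph of a map $(a,b)\colon U\to W\oplus W^*$ such that the planes $a(U)$ and $b(U)$ are perfectly paired. An element of $H$ that preserves this graph fixes $a(U)$ and $b(U)$ pointwise, so it is the identity. Hence the orbit of $J_4$ under $H\times\C^*$ has dimension $9$, and a general class has dimension $30+9=39$.

A general class is irreducible. Indeed, if $(J_i,J_j)\neq0$, the moves (N1) can conjugate the pair $(J_i,J_j)$ by any element of the $\SL_2$ that it generates, and so they can exchange the two lines. Thus (N4) follows from the other moves. A general $4$-tuple generates $\g$ by Theorem~\ref{thm:csuw}, so
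\[
\dim X(\cN)=8+39-28=19.
\]

\emph{Basic functions.} By the last paragraph of the previous proof, the basic functions of $(J_1,J_2,J_3)$ generate a field of transcendence degree $4$. For a fixed triple, the functions $(J_4,w)$ give the projection $\OO\to\mathfrak{sl}(W)^*$. The annihilator of the image of its differential at $J_4$ is the stabiliser of $J_4$ in $\mathfrak{sl}(W)$, which is zero. So this projection is dominant. The basic functions therefore have transcendence degree $4+8=12=\dim\OO^4/G$.

Choose finitely many of them, defining a map $\rho$, and a dense open set $\Omega\subset\OO^4$ of general tuples on which the fibres of $\rho$ have dimension $28$. If $\cN$ meets $\Omega$, then $\rho(\cN)$ has dimension $11$. So $L$ is algebraic over $F$, and the action on $X(\cN)$ is primitive.

Suppose that a second class $\cN'$ meets $\Omega$ and gives a conjugate action. Then $\overline{\rho(\cN')}=\overline{\rho(\cN)}$ by Lemma~\ref{lem:recover}. The preimage of this set in $\Omega$ has dimension $39$, so there are only finitely many possibilities for $\cN'$. This leaves uncountably many conjugacy classes of actions.
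\end{proof}

\subsection{Gizatullin's actions}

\begin{proof}[Proof of Theorem~\ref{thm:giz}]
After a linear substitution, a net can be written $(X,Y,1)$, where the pair $(X,Y)$ is defined up to conjugation. Being symmetric is invariant under the moves. So is $r$: this is clear for linear substitutions, and for inversion it follows from
\[
[X^{-1},Y^{-1}]=X^{-1}Y^{-1}[X,Y]Y^{-1}X^{-1}.
\]

\emph{Operations realised by moves.} Linear substitutions give all affine changes of $(X,Y)$, and also $(X,Y)\mapsto(X^{-1},X^{-1}Y)$. If $\mu_1,\mu_2\in\PGL_2(\C)$ are not affine, then $(X,Y)\mapsto(\mu_1(X),\mu_2(Y))$, whenever it is defined, is an inversion composed with affine changes. A product of two such operations, the first of them general, gives $(\mu(X),Y)$.

Combining these, we can multiply $Y$ on the left by $(X-s)^{\pm1}$ for any $s$ that is not an eigenvalue of $X$. Hence we can multiply it by any invertible $a(X)$, with $a\in\C(x)$. Conjugating $Y\mapsto Y+1$ by these operations and composing, we can add any $b(X)$ to $Y$. Thus the maps of Lemmas~\ref{lem:jonq} and~\ref{lem:shear} are realised by Gizatullin moves as
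\[
(X,Y)\mapsto(\mu(X),a(X)Y+b(X))\qquad\text{and}\qquad(X,Y)\mapsto(X+sY,Y).
\]

\emph{Comparison with bundles.} To data $(q,p,v,w)$ with $w_i(v_i)=0$ we attach the pair
\begin{equation}\label{eq:pair}
X=\operatorname{diag}(q_i),\qquad Y_{ii}=p_i,\qquad Y_{ij}=c_{ij}/q_{ij}\quad(i\neq j).
\end{equation}
It satisfies $[X,Y]=(c_{ij})$. Up to conjugation, it depends only on $q$, $p$ and the $J_i=v_i\otimes w_i$. The first operation above acts on these data by the formulas of Lemma~\ref{lem:jonq}. To see this for $\mu$, use that
\[
\frac{\mu(q_i)-\mu(q_j)}{q_{ij}}=\frac1{d(q_i)d(q_j)}\qquad\text{and}\qquad\mu'=d^{-2},
\]
where $d$ is the denominator of $\mu$, normalised to have determinant one.

Lift $\Xi$ to the data $(q,p,v,w)$ by letting the $J_j$ act on vectors and covectors. Put $B_{ij}=c_{ij}/q_{ij}^2$ for $i\neq j$, and $B_{ii}=0$. Differentiating along $\Xi$, we find
\[
\dot X=Y+[B,X],\qquad \dot c=[B,c],\qquad \dot Y_{ii}=[B,Y]_{ii}.
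\]
The first two equations show that $\dot Y-[B,Y]$ commutes with $X$, so $\dot Y=[B,Y]$ by the third. Thus $\Xi$ induces the shear $(X+sY,Y)$, up to infinitesimal conjugation.

The proof of Proposition~\ref{prop:trans} now applies with $\cM^m$ replaced by the space of pairs of matrices, and with conjugations added to $\Gamma$. It shows that pairs \eqref{eq:pair} with Nielsen equivalent tuples are connected by Gizatullin moves.

\emph{Proof of (1).} If the discriminant is reduced, then after a general substitution $X$ has distinct eigenvalues, and we can diagonalise it. The matrix $[X,Y]$ then has zero diagonal. Factoring it through a space $V$ of dimension $r$ puts the pair in the form \eqref{eq:pair}, with the $v_i$ spanning $V$ and the $w_i$ spanning $V^*$. If the discriminant is also irreducible, then $X$ and $Y$ have no common proper invariant subspace, so the tuple is connected.

In case (a) of Lemma~\ref{lem:AC}, we can take $(c_{ij})$ skew-symmetric, and the net is symmetric. Conversely, for a symmetric net, $(X,Y)$ is conjugate to $(X^T,Y^T)$, necessarily by a diagonal matrix. So all $\delta_{ijk}$ vanish. As being symmetric is invariant under the moves, this excludes case (b). For given $r$, each case gives at most one Nielsen class, which proves (1).

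\emph{Proof of (2).} A general point of $\mathbb S_2(n)$ is represented by $(X,Y,1)$, with $X$ diagonal and $Y$ symmetric. This representative is unique up to signed permutations. The matrix $(c_{ij})$ is then a general skew-symmetric matrix. It is the Gram matrix of $n$ vectors in a symplectic space of dimension $2\lfloor n/2\rfloor$, and these vectors are unique up to the symplectic group. Passing from $v_i$ to $J_i$ forgets exactly the signs.

So \eqref{eq:pair} defines a birational map $X(\Sp_{2\lfloor n/2\rfloor},n)\dashrightarrow\mathbb S_2(n)$. We have seen that it commutes with the maps of Lemmas~\ref{lem:jonq} and~\ref{lem:shear}, which generate $\Bir(\PP^2)$. The last assertion follows from Theorem~\ref{thm:actions}.
\end{proof}

\end{document}
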